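\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\bK}{\breve{K}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}

\newtheoremstyle{ital}{}{}{\itshape}{}{\scshape}{.}{ }{(\thmnumber{#2}) \thmname{#1}}
\newtheoremstyle{rom}{}{}{}{}{\scshape}{.}{ }{(\thmnumber{#2}) \thmname{#1}}
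\theoremstyle{ital}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{rom}
\newtheorem{question}[theorem]{Question}
\newcommand{\numero}{\medskip\refstepcounter{theorem}\noindent(\thetheorem)\ }

\title{On the finiteness of the cohomology of compact linear groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a local field of characteristic $p>0$ and $\Gamma$ a topologically finitely generated compact subgroup of $\GL_n(K)$. We prove that, if $\Gamma$ is torsion-free, then it is of type $\FP_\infty$: its continuous cohomology with finite $p$-primary coefficients is finite in every degree. This extends a theorem of Lazard to positive characteristic. More generally, it is enough that $\Gamma$ have no infinite normal subgroup of unipotent matrices. The main step is the case of a compact open subgroup of a simply connected semisimple $K$-group. We treat all such groups by one argument, with no assumption on $p$, on the rank or on the ramification. In particular the ramified odd unitary groups in characteristic $2$ are included.
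\end{abstract}

\section*{Introduction}

We first recall what happens in characteristic zero. A compact subgroup $\Gamma$ of $\GL_n(\mathbb{Q}_p)$ is a $p$-adic Lie group. Lazard \cite{La} showed that the mod $p$ cohomology of a suitable open subgroup of $\Gamma$ is an exterior algebra on $\dim\Gamma$ generators. Hence $\Gamma$ is \emph{of type $\FP_\infty$}, that is, $\ZZ_p$ has a resolution by finitely generated projective $\ZZ_p[[\Gamma]]$-modules. For a pro-$p$ group this means that all the groups $H^i(\Gamma,\FF_p)$ are finite. The cases $i=1$ and $i\leq 2$ express finite generation and finite presentation.

Over a local field $K$ of characteristic $p$ the picture changes. The groups $\FF_p[[t]]$ and $\FF_p[[t]]^\times$ are not finitely generated. There are finitely generated compact subgroups of $\GL_2(K)$ which are not finitely presented. A compact open subgroup of a non-trivial semisimple group has infinite virtual cohomological dimension, and its completed group algebra is not noetherian. So Lazard's method does not apply.

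There are nevertheless positive results in degree $2$. Lubotzky and Shalev \cite{LS} proved that the $\FF_p[[t]]$-perfect groups are finitely presented; these include most first congruence subgroups of Chevalley groups. Capdeboscq, Lubotzky and R\'emy \cite{CLR} bounded the size of presentations in the Chevalley case. Ershov \cite{Er} proved finite presentability of the norm one group of a division algebra, apart from a few small cases. We know of no published finiteness theorem for these groups in all degrees.

We shall prove the following two statements.

\smallskip
\noindent (I) A topologically finitely generated compact subgroup of $\GL_n(K)$ is of type $\FP_\infty$ if it has no infinite normal subgroup consisting of unipotent matrices (Theorem \ref{th:linear}). This applies to every torsion-free one, and to every just infinite pro-$p$ group linear over $K$ (Corollary \ref{cor:linear}).

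\smallskip
\noindent (II) For every simply connected semisimple $K$-group $G$, the compact open subgroups of $G(K)$ are of type $\FP_\infty$ (Theorem \ref{th:main}).

\smallskip
A theorem of Pink \cite{Pi} reduces (I) to (II). It gives no control on the group $G$ which appears, so we need (II) without exceptions.

To prove (II) we write an Iwahori subgroup as the group of fixed points of a Frobenius endomorphism $F$ of a pro-algebraic group $H$. Its cohomology is that of $H$ with coefficients in the regular representation, twisted by $F$ on one side. We filter this representation and show that only finitely many subquotients contribute in each degree. This is the method used by Bendel, Nakano and Pillen \cite{BNP} for finite groups of Lie type. The filtration is modelled on van der Kallen's for Borel subgroups \cite{vdK}, and on the Peter--Weyl theorem for Iwahori groups proved in characteristic zero by Feigin, Khoroshkin, Makedonskyi and Orr \cite{FKMO}.

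Two difficulties remain. First, a wildly ramified group has no loop rotation, so the grading on which that theory rests is missing. We recover it by degenerating $H$. Second, each subquotient is infinite dimensional, being a family over a space of divisors on the formal disc. We show that its contribution is supported at the origin, by moving the divisors with substitutions $t\mapsto t+t^Nh(t)$.

In section 1 we describe $H$ in coordinates and construct its degeneration. In section 2 we build the filtration and prove (I) and (II). Section 3 gives examples and two questions.

\section{Notations and preliminaries}

\subsection{Notations}

The following conventions are in force throughout.

\smallskip
\noindent -) $K=\FF_q((t))$, $k$ is an algebraic closure of $\FF_q$, and $\bK=k((t))$. The valuation of $\bK$ and of its extensions is $\omega$.

\smallskip
\noindent -) $\OO(Y)$ is the ring of regular functions on an affine $k$-scheme $Y$. Cohomology is rational for group schemes and continuous for profinite groups.

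\smallskip
\noindent -) $M^\vee$ is the dual of a vector space $M$. It is the graded dual if $M$ is graded, and the continuous dual if $M$ is pseudocompact.

\numero\label{n:FP} All our profinite groups have an open pro-$p$ subgroup. Such a group is of type $\FP_\infty$ if and only if its cohomology with finite $p$-primary coefficients is finite in each degree. It suffices to test this on one open pro-$p$ subgroup, with coefficients $\FF_p$ (see \cite{SW}). The property is therefore invariant under commensurability and under dividing by a finite normal subgroup. By the Hochschild--Serre spectral sequence it is stable under extensions.

\subsection{Iwahori groups}

From here to the end of section 2.4, $G$ is an absolutely almost simple, simply connected $K$-group. Our references for Bruhat--Tits theory are \cite{BT1,BT2}.

The group $G$ is quasi-split over $\bK$. Choose a $K$-torus which is maximal split over $\bK$ and whose apartment contains a Galois-stable alcove. Let $T$ be its centralizer, $X$ its character group and $\Phi\subset X$ the relative root system over $\bK$. The Iwahori subgroup of $G(\bK)$ attached to the alcove is the group of $k$-points of a connected pro-algebraic group
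$$H=S\ltimes H^+.$$
Here $S$ is a $k$-torus with character group $X$, and $H^+$ is pro-unipotent. The group $H$ is defined over $\FF_q$. If $F$ is its Frobenius endomorphism, then $H^F$ is an Iwahori subgroup of $G(K)$. We fix a Euclidean norm on $X\otimes\mathbb{R}$, invariant under the Weyl group, for which $F$ acts as $q$ times an isometry. We write $k_\nu$ for the one-dimensional module of weight $\nu\in X$.

\numero\label{n:coord} For each positive system of roots we have $H^+=N^-T^+N^+$. Here $T^+\subset T$, and $N^\pm$ is the product of the intersections of $H^+$ with the root groups $U_a$, for $\pm a$ positive and non-divisible. To such a root $a$ is attached a separable extension $L_a=k((\varpi_a))$ of $\bK$. We now list coordinates, and attach to each one an affine function on the apartment.

\smallskip
\noindent -) If $2a\notin\Phi$, then $U_a(\bK)=\{x_a(u)\mid u\in L_a\}$. To the coefficient of $\varpi_a^j$ in $u$ we attach $a+\omega(\varpi_a^j)$.

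\smallskip
\noindent -) If $2a\in\Phi$, then $L_a/\bK$ is quadratic and $U_a(\bK)=\{x_a(u,v)\mid v+\bar v=u\bar u\}$, filtered by $\omega(v)/2$. Choose $\lambda\in L_a$ of trace $1$ and maximal valuation, and $\eta\neq0$ of trace $0$. By maximality $\omega(\lambda/\eta)\notin\omega(\bK^\times)$. Writing $v=\lambda u\bar u+\eta w$ with $w\in\bK$, we get
\begin{equation}\label{eq:orth}
\omega(v)=\min\{\omega(\lambda)+2\omega(u),\ \omega(\eta w)\}.
\end{equation}
To the coefficient of $\varpi_a^j$ in $u$ we attach $a+\omega(\varpi_a^j)+\omega(\lambda)/2$. To the coefficient of $t^j$ in $w$ we attach $2a+\omega(\eta t^j)$.

\smallskip
\noindent -) Since $G$ is simply connected, $T^+(k)=\prod a^\vee(1+\varpi_ak[[\varpi_a]])$, where $a$ runs over the simple roots. To the coefficient of $\varpi_a^j$, $j\geq1$, we attach the constant $\omega(\varpi_a^j)$.

\smallskip
The ring $\OO(H^+)$ is the polynomial ring in those coordinates whose affine function is positive on the alcove. These functions, with their multiplicities, are the positive roots of an affine Kac--Moody algebra. Indeed, after a change of origin the list above is the list of \cite[Proposition 6.3, Corollaries 7.4 and 8.3]{Kac} for the absolute type of $G$, twisted by $\max_a[L_a:\bK]$. It does not depend on whether the ramification is tame.

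We denote the simple affine roots by $\hat\alpha_i$ and their gradients by $\alpha_i\in X$. We rescale $\omega$ so that all the $\hat\alpha_i$ take the value $1$ at a point $o$ of the alcove.

\numero\label{n:rankone} Let $a$ be simple. We normalize $x_{\pm a}$ so that they are given by unitriangular matrices in $\SL_2$ or $\SU_3$, with corner entry $u$ or $v$ respectively. Looking at the upper left entry of a product, one finds that the components in $T^+$ of
$$x_a(u)x_{-a}(u')\qquad\text{and}\qquad x_a(u,v)x_{-a}(u',v')$$
are $a^\vee(1+uu')$ and $a^\vee(1+uu'+vv')$ respectively.

\numero\label{n:subst} Let $\widetilde K$ be the splitting field of $G$ over $\bK$. Then $G(\bK)$ is the group of Galois-fixed points in $\mathbf{G}(\widetilde K)$, where $\mathbf G$ is split over $\FF_p$ and the Galois action is twisted by pinned automorphisms. On points, $F$ is the composite of three maps: an automorphism of $\widetilde K$ extending the Frobenius of $\bK/K$, a pinned automorphism, and conjugation by an element $n$ of the adjoint group normalizing $T$.

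Fix a large integer $N$. For $h\in k[t]$ let $g_h$ be the substitution $t\mapsto t+t^Nh(t)$. By Hensel's lemma it has a unique extension to $\widetilde K$ close to the identity. By uniqueness this extension commutes with the Galois group. The coefficients of the series $g_h(\varpi_a)$ are polynomials in those of $h$. Thus $g_h$ acts on $G(\bK)$, preserves the root groups and their filtrations, and gives an automorphism of $H$ which is the identity on $S$.

Let $h^{(q)}$ be obtained by raising the coefficients of $h$ to the power $q$. Uniqueness also gives
$$F\circ g_h=g'_h\circ F,$$
where $g'_h$ is $g_{h^{(q)}}$ followed by conjugation by $n\,g_{h^{(q)}}(n)^{-1}$. This last element lies in the adjoint torus. So $g'_h$ is an automorphism of $H$ which is the identity on $S$ and agrees with $g_{h^{(q)}}$ on $T^+$.

\subsection{The associated graded group}

Let $x$ be a point of the closed alcove. The \emph{$x$-degree} of a coordinate is the value at $x$ of its affine function. Let $U_x\subset H^+$ be defined by the vanishing of the coordinates of $x$-degree $0$. It is the pro-unipotent radical of the parahoric group $P_x$, and $U_o=H^+$.

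\begin{lemma}\label{l:gauss}
The increasing filtration of $\OO(U_x)$ by $x$-degree does not depend on the positive system or on the order of the factors. It is preserved by the comultiplication, by the antipode, and by conjugation by $P_x(k)$.
\end{lemma}

\begin{proof}
Let $B$ be the polynomial ring in finitely many coordinates $c$ of $U_x\times U_x$. Let $g,g'\in U_x(B)$ be the tautological points, with the other coordinates set to zero. For $0<\theta<1$, extend $\omega$ to the Gauss valuation with $\omega(c)=-\theta\deg c$. Let $\mathcal B$ and $\KK$ be the completions of $\bK\otimes_kB$ and of its fraction field. Then $\mathcal B$ is a subring of both $\KK$ and $B((t))$.

The field $\KK$ is linearly disjoint from $\widetilde K$. On $L_a\otimes_{\bK}\mathcal B$ we have
$$\omega\Big(\sum_j b_j\varpi_a^j\Big)=\min_j\big(\omega(\varpi_a^j)-\theta\deg b_j\big),\qquad b_j\in B.$$
Formula (\ref{eq:orth}) remains true, since $\lambda,\eta$ remain an orthogonal basis.

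The root datum of $G(\KK)$ is valued by the same formulas as that of $G(\bK)$ \cite[4.2]{BT2}. Consider the elements of the big cell of $G(\KK)$ whose root components have positive depth at $x$ and whose torus coordinates are principal units. By \cite[6.4]{BT1} they form a group $\mathcal U$. This group is independent of the positive system and of the order of the factors, and it is normalized by $P_x(k)$.

Since $\theta<1$, the points $g,g'$ lie in $\mathcal U\cap G(\mathcal B)$, and hence so does $gg'$. Elements of $\mathcal B$ which are principal units of $\KK$ are invertible in $\mathcal B$. So the factorization of $gg'$ in the big cell takes place over $\mathcal B$, and it agrees with the factorization over $B((t))$. For every coordinate $\xi$, membership of $gg'$ in $\mathcal U$ now gives $\theta\deg\xi(gg')<\deg\xi$. Letting $\theta$ tend to $1$ proves the claim for the comultiplication. The same argument applies to $g^{-1}$, to a conjugate of $g$, and to another factorization of $g$.
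\end{proof}

From now on ``degree'' means $o$-degree, and $\OO(S)$ has degree $0$. We put
$$H_0=\Spec\gr\OO(H)=S\ltimes H_0^+,\qquad \widehat H_0=H_0\rtimes\Gm,$$
where $\Gm$ acts through the grading. We identify a character $(\nu,d)$ of $S\times\Gm$ with the affine function of gradient $\nu$ and value $d$ at $o$.

\begin{proposition}\label{p:axioms}
The group $H_0$ has the following properties.
\begin{enumerate}
\item[1)] For every positive system, $H_0^+=N_0^-T_0^+N_0^+$ with $T_0^+$ commutative.
\item[2)] For every $i$, $\widehat H_0$ is the inverse image of a Borel subgroup in a group $M_i\ltimes U_{i}$. Here $U_i$ is pro-unipotent and $M_i$ is reductive, with maximal torus $S\times\Gm$, roots $\pm\hat\alpha_i$ and coroots $\pm\alpha_i^\vee$.
\item[3)] Every $S$-invariant homomorphism $H_0^+\to\Ga$ is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Part 1) follows from Lemma \ref{l:gauss}.

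For 2), let $x$ be an interior point of the face $\hat\alpha_i=0$ of the alcove, and put $U_i=\Spec\gr\OO(U_x)$. The $x$-degree and the $o$-degree differ by a linear function of the $S$-weight, so they give the same associated graded groups. By Lemma \ref{l:gauss}, $P_x$ acts by conjugation on $\gr\OO(U_x)$. The subgroup $U_x$ acts trivially, because it changes a function only by terms of lower $x$-degree. So the reductive group $P_x/U_x$ acts on $U_i$.

The part of $\OO(H_0)$ of $x$-degree $0$ is the ring of functions on the Borel subgroup $H/U_x$. Hence $H_0=(H/U_x)\ltimes U_i$, for the restriction of this action. We take $M_i=(P_x/U_x)\rtimes\Gm$.

For 3), such a homomorphism kills $N_0^\pm$. It therefore kills the torus component of every element of $N_0^+N_0^-$. It suffices to show that, for $a$ simple and $j\geq1$, all the elements $a^\vee(1+c\varpi_a^j)$, $c\in k$, occur as such components, since they generate a dense subgroup of $T_0^+(k)$.

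If $2a\notin\Phi$, then $\omega(\varpi_a^j)$ is a sum of two positive affine roots of gradients $a$ and $-a$. The first formula of (\ref{n:rankone}) gives the result.

Suppose that $2a\in\Phi$. Consider the affine roots of gradient $\pm2a$, together with the doubles of those of gradient $\pm a$. For each sign they are spaced by $\omega(\varpi_a)$, and the two kinds alternate. The smallest positive ones for the two signs add up to $\omega(\varpi_a)$, and exactly one of these two is a root. Hence $\omega(\varpi_a^j)$ is a sum of two positive functions of this list, of opposite gradients, at least one of which is a root.

Take the two corresponding points with a single non-zero coordinate, $c_1$ and $c_2$. In (\ref{n:rankone}) we then have $uu'=0$. Moreover $vv'$ is a non-constant monomial in $c_1,c_2$, of degree $\omega(\varpi_a^j)$, times a fixed element of valuation $\omega(\varpi_a^j)$. Only its leading term survives in $H_0$, and this gives the required elements.
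\end{proof}

\section{Finiteness}

\subsection{Truncations}

For $\mu,\nu\in X$, let $e_\mu Re_\nu$ be the graded dual of the space of $f\in\OO(H_0)$ such that $f(sgs')=\mu(s)f(g)\nu(s')$ for $s,s'\in S$. The direct sum $R$ of these spaces is a non-negatively graded ring, whose degree $0$ part is spanned by orthogonal idempotents $e_\nu$. The antipode gives an anti-automorphism with $e_\nu\mapsto e_{-\nu}$. So every statement on left modules has a counterpart for right modules.

Our $R$-modules are graded, bounded below, and finite dimensional in each degree. Their duals are rational $\widehat H_0$-modules. The projective module $Re_\nu$ is a copy of $\Dist(H_0^+)$, and its dual is injective. In $\RHom$ and $\Ext$ we take the direct sum over all shifts of the grading. We write $\ch M\in\ZZ[X][[\zeta]]$ for the Euler character of a complex, where $\zeta$ records the degree. Thus
$$\ch Re_\nu=e^\nu/\Theta,\qquad \Theta=\prod(1-e^{\beta}\zeta^{d}),$$
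the product being over the positive affine roots $(\beta,d)$, with multiplicities.

\numero\label{n:trunc} Let $\Lambda\subset X$ be finite, and let $e$ stand for the family $(e_\nu)_{\nu\notin\Lambda}$. We put
$$R_\Lambda=R/ReR,\qquad R^\Lambda=\mathrm{cone}\big(Re\otimes^{\mathbf L}_{eRe}eR\to R\big),\qquad \Pi(\Lambda,\mu)=R^\Lambda e_\mu,$$
using the normalized bar construction. In each internal degree, $\Pi(\Lambda,\mu)$ is a bounded complex of finite dimensional spaces. We have $H_0(R^\Lambda)=R_\Lambda$.

Let $\DD_\Lambda$ be the derived category of homologically bounded below complexes whose homology has all its weights in $\Lambda$. For $\mu\in\Lambda$, the complex $\Pi(\Lambda,\mu)$ belongs to $\DD_\Lambda$. It consists of $Re_\mu$ and of shifts of modules $Re_\nu$ with $\nu\notin\Lambda$. Hence
\begin{equation}\label{eq:univ}
\RHom(\Pi(\Lambda,\mu),Y)=e_\mu Y\qquad\text{for }Y\in\DD_\Lambda,
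\end{equation}
and this property characterizes $\Pi(\Lambda,\mu)$ in $\DD_\Lambda$.

In the same way, $\ch\Pi(\Lambda,\mu)$ is the only series supported on $\Lambda$ whose product with $\Theta$ has coefficient $\delta_{\lambda\mu}$ at $e^\lambda$ for all $\lambda\in\Lambda$. Uniqueness holds because $\Theta\equiv1\bmod\zeta$. Let $c_{\mu\nu}\in\ZZ[[\zeta]]$ be the Euler characteristic of $e_\mu R^\Lambda e_\nu$. It follows that, for $\mu,\nu\in\Lambda$,
\begin{equation}\label{eq:schur}
\ch\Pi(\Lambda,\nu)=\ch\Pi(\Lambda\setminus\{\mu\},\nu)+\frac{c_{\mu\nu}}{c_{\mu\mu}}\ch\Pi(\Lambda,\mu).
\end{equation}

\subsection{Reflections}

In this subsection $\Lambda$ is the set of points of $X$ in a closed ball with centre $z\in X\otimes\mathbb R$, and $\Sigma\subset\Lambda$ is the set of those on its boundary.

Fix $i$ and write $\alpha=\alpha_i$. Put $c=\lfloor\langle z,\alpha^\vee\rangle\rfloor$ and
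$$n(\lambda)=\langle\lambda,\alpha^\vee\rangle-c,\qquad s\lambda=\lambda-n(\lambda)\alpha,\qquad \varepsilon=n(z)\in[0,1).$$
The map $s$ is an orthogonal affine reflection preserving $X$. We say that $\mu\in\Sigma$ is \emph{low} if $\langle z-\mu,\alpha^\vee\rangle>0$.

\numero\label{n:dem} The group $M_i\ltimes U_i$ of Proposition \ref{p:axioms} acts on the projective line $(M_i\ltimes U_i)/\widehat H_0$. Pull back $\GL_2\to\PGL_2$ along this action. We get a central extension by $\Gm$, which splits over $\widehat H_0$. Consider its modules of central weight $-c$, so that the Weyl reflection acts on their $S$-weights by $s$.

Restriction of these modules to $\widehat H_0$ is fully faithful on derived categories, because $R\Gamma(\mathbb P^1,\OO)=k$. Its right adjoint is derived induction, and by Serre duality it also has a left adjoint. Transporting all this to $R$-modules by duality, we obtain the Demazure functors $L$ and $D$. They come with a unit $Y\to LY$ and a counit $DY\to Y$, and they satisfy
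$$\RHom(LY,Y')=\RHom(Y,DY'),\qquad \RHom(LY,LY')=\RHom(Y,LY').$$
On $LY$ and on $DY$, a Weyl element identifies the weight spaces for $\lambda$ and $s\lambda$.

By the cohomology of line bundles on $\mathbb P^1$, the complexes $Lk_{s\lambda}$ and $Dk_\lambda$ have the same weights, each with multiplicity one:

\smallskip
\noindent -) if $n(\lambda)\leq0$, they are $\lambda,\lambda+\alpha,\dots,s\lambda$, and the unit and counit are non-zero;

\smallskip
\noindent -) if $n(\lambda)>0$, they are the points of $\lambda+\ZZ\alpha$ strictly between $s\lambda$ and $\lambda$.

\smallskip
These functors have finite amplitude. On modules with weights in a given finite set they shift internal degrees by a bounded amount. So assertions about weight spaces can be checked on the modules $k_\lambda$.

\begin{lemma}\label{l:refl}
Let $\mu\in\Sigma$ be low.
\begin{enumerate}
\item[1)] For $Y\in\DD_{s\Lambda}$, the weights of $LY$ lie in $\Lambda\cap s\Lambda$, and the unit $e_{s\mu}Y\to e_{s\mu}LY$ is an isomorphism.
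\item[2)] $L\Pi(s\Lambda,s\mu)\simeq\Pi(\Lambda,\mu)$, up to a shift of the grading.
\item[3)] If $\varepsilon>0$ and $\nu\in\Sigma$ is not low, then $e_\nu\Pi(\Lambda,\mu)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a line parallel to $\alpha$, the distance to $z$ is an increasing function of $|n(\cdot)-\varepsilon|$. Let $\lambda\in\Lambda$. The weights listed in (\ref{n:dem}) then lie in $\Lambda$, and by symmetry in $s\Lambda$. They lie in the open ball, with the following exceptions when $\lambda\in\Sigma$ and $n(\lambda)\leq0$: the weight $\lambda$ itself and, if $\varepsilon=0$, the weight $s\lambda$.

In particular $\mu$ occurs only for $\lambda=\mu$, and by symmetry the same holds for $s\mu$. This proves 1). It also shows that, for $Y'\in\DD_\Lambda$, we have $DY'\in\DD_{s\Lambda}$ and $e_\mu DY'\simeq e_\mu Y'$. Therefore
$$\RHom(L\Pi(s\Lambda,s\mu),Y')=e_{s\mu}DY'\simeq e_\mu DY'\simeq e_\mu Y',$$
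which gives 2) by (\ref{eq:univ}). Finally, a weight $\nu$ as in 3) occurs in no $Lk_{s\lambda}$ with $\lambda\in\Lambda$.
\end{proof}

The next proof applies Demazure functors along a translation and compares gradings. This device is used for current algebras in \cite{FKM}.

\begin{lemma}\label{l:two}
Assume that $\Sigma=\{\mu,\nu\}$ with $\mu\neq\nu$, and that $z-\mu$ is orthogonal to no root. Write $\Pi_\lambda=\Pi(\Lambda,\lambda)$. One of the following holds.
\begin{enumerate}
\item[(a)] $e_\nu\Pi_\mu=0$.
\item[(b)] There is a homogeneous morphism $f:\Pi_\nu\to\Pi_\mu$ such that composition with $f$ gives isomorphisms
$$\RHom(\Pi_\nu,\Pi_\nu)\xrightarrow{\ \sim\ }\RHom(\Pi_\nu,\Pi_\mu)\xleftarrow{\ \sim\ }\RHom(\Pi_\mu,\Pi_\mu).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Take an index $i$ for which $\mu$ is low.

Suppose first that $\nu$ is not low. If $\varepsilon>0$, then (a) holds by Lemma \ref{l:refl}, 3). If $\varepsilon=0$, then $s\Lambda=\Lambda$ and $s\Sigma=\Sigma$, so that $\nu=s\mu$ and $\Pi_\mu=L\Pi_\nu$. Then (b) holds with $f$ the unit. The first isomorphism is Lemma \ref{l:refl}, 1), and the second is in (\ref{n:dem}).

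Suppose now that $\nu$ is low too. By Lemma \ref{l:refl}, the functor $L$ takes $\Pi(s\Lambda,s\mu)$ and $\Pi(s\Lambda,s\nu)$ to $\Pi_\mu$ and $\Pi_\nu$, and it induces isomorphisms on the four complexes $\RHom$ between them. So it is enough to prove the lemma for the reflected configuration $(sz,s\mu,s\nu)$.

Let us record what happens to the gradings in this case. The homology of $e_\nu R^\Lambda e_\mu$ has $(S\times\Gm)$-weights $(\nu-\mu,d)$ for the adjoint action. Its isomorphism with the homology of $e_{s\nu}R^{s\Lambda}e_{s\mu}$ comes from a Weyl element of $M_i$. It therefore transforms these affine functions by the simple reflection $s_i$ of the affine Weyl group.

Choose $\beta$ in the translation lattice of the affine Weyl group, in the open Weyl chamber determined by $z-\mu$, and with $(\nu-\mu)(\beta)\neq0$. Let $s_{i_1}\cdots s_{i_m}$ be a reduced expression of the translation by $-\beta$. Each affine root $s_{i_1}\cdots s_{i_{j-1}}\hat\alpha_{i_j}$ is positive on the alcove and negative on its translate. So its gradient is positive on $\beta$, and has positive scalar product with $z-\mu$. This says that, if we reflect the configuration successively for the indices $i_1,i_2,\dots$, then the image of $\mu$ is low at every step.

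If the image of $\nu$ fails to be low at some step, we are done. Otherwise the $m$ reflections compose to an isometry preserving $X$ with trivial linear part. The final configuration is then a translate of the initial one by an element of $X$, and it has the same complexes up to tensoring by a character. Hence each homology group of $e_\nu\Pi_\mu$ is isomorphic to its own shift by $(\nu-\mu)(\beta)\neq0$. Since its grading is bounded below, it is zero.
\end{proof}

\subsection{The filtration of the regular representation}

We call $(\Lambda,\mu)$ a \emph{pointed ball} if $\Lambda$ is as in 2.2 and $\Sigma=\{\mu\}$. We then put
$$W=R_\Lambda e_\mu,\qquad A=e_\mu R_\Lambda e_\mu,\qquad W'=e_\mu R_\Lambda.$$

\numero\label{n:comm} After a small move of the centre, $\mu-z$ is orthogonal to no root. Call a root positive if its scalar product with $\mu-z$ is positive. Adding a non-empty sum of positive roots to $\mu$ takes it out of $\Lambda$. So $N_0^+$ fixes $e_\mu\in W$. By Proposition \ref{p:axioms}, 1), the ring $A$ is a quotient of $\Dist(T_0^+)$, and hence is commutative.

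\begin{proposition}\label{p:bound}
For every pointed ball there are integers $d_1,\dots,d_m\geq1$ and a polynomial $\rho\in\NN[X][\zeta]$, with coefficient $1$ at $e^\mu$, such that:
\begin{enumerate}
\item[1)] $\ch\Pi(\Lambda,\mu)=\rho/\prod_j(1-\zeta^{d_j})$;
\item[2)] the algebra $A$ is generated by homogeneous elements of degrees $d_1,\dots,d_m$;
\item[3)] the $A$-module $W$ is generated by a family of homogeneous weight vectors with generating function $\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on the cardinality of $\Lambda$.

Let $\Lambda=\{\mu\}$. If $W\neq k_\mu$, then $W$ has a quotient which is a non-split extension of $k_\mu$ by itself, contrary to Proposition \ref{p:axioms}, 3). So 2) and 3) hold with $m=0$ and $\rho=e^\mu$. By (\ref{n:trunc}), part 1) says that the coefficient of $e^0$ in $\Theta$ is $1$. The Weyl--Kac denominator identity \cite[10.4]{Kac} expresses $\Theta$ as a signed sum of monomials with exponents $\varrho-w\varrho$, where $\varrho$ is the affine Weyl vector. If $\varrho-w\varrho$ is a multiple of the null root, then equality of the norms of $\varrho$ and $w\varrho$ forces $w\varrho=\varrho$, and so $w=1$. This proves 1).

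In general, move $z$ towards $\mu$, keeping $\mu$ on the boundary, until another point of $\Lambda$ reaches the boundary. If the initial centre is generic, exactly one point $\nu$ does so, and at that moment neither $z-\mu$ nor $z-\nu$ is orthogonal to a root. Apply Lemma \ref{l:two} to $(\mu,\nu)$ and to $(\nu,\mu)$. We get morphisms
$$f:\Pi_\nu\to\Pi_\mu,\qquad f':\Pi_\mu\to\Pi_\nu,$$
which we take to be zero in case (a). In case (b) they have positive degree. Let $\phi,\phi'$ be the corresponding powers of $\zeta$ in case (b), and $0$ in case (a).

Both $(\Lambda\setminus\{\nu\},\mu)$ and $(\Lambda\setminus\{\mu\},\nu)$ are pointed balls. We mark their data with a superscript $-$. In case (a), formula (\ref{eq:univ}) gives $\Pi_\mu^-=\Pi_\mu$. In case (b), the cone of $f$ has no weight $\nu$, and (\ref{eq:univ}) identifies it with $\Pi_\mu^-$. The same holds for $f'$. Hence
$$\ch\Pi_\mu^-=\ch\Pi_\mu-\phi\ch\Pi_\nu,\qquad \ch\Pi_\nu^-=\ch\Pi_\nu-\phi'\ch\Pi_\mu.$$
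Writing $W_\lambda=H_0(\Pi_\lambda)$, we also have $W_\mu^-=W_\mu/fW_\nu$ and $W_\nu^-=W_\nu/f'W_\mu$.

If $f=0$ there is nothing more to prove. Otherwise $c_{\mu\mu}=c_{\nu\nu}$. The coefficient of $e^\mu$ in $\ch\Pi_\mu^-$ and that of $e^\nu$ in $\ch\Pi_\nu^-$ are then both equal to $(1-\phi\phi')c_{\mu\mu}$. So these two characters have the same denominator $\prod_j(1-\zeta^{d_j})$, and
$$\ch\Pi_\mu=\frac{\rho_\mu^-+\phi\rho_\nu^-}{(1-\phi\phi')\prod_j(1-\zeta^{d_j})}.$$
This is 1). The kernel of $A\to A_\mu^-$ is generated by $ff'$, which gives 2).

By (b), the map $f:W_\nu\to W_\mu$ is semilinear for an isomorphism $e_\nu R_\Lambda e_\nu\simeq A$. Lift the generators of $W_\mu^-$ and of $W_\nu^-$, and apply $f$ to the latter. The resulting family generates $W_\mu/ff'W_\mu$ over $A$. Since $ff'$ is zero or has positive degree, it generates $W_\mu$. This is 3).
\end{proof}

Fix a point $z_0$ whose distances to the elements of $X$ are all different, and order $X$ by distance to $z_0$. Each pair $(\{\lambda\leq\mu\},\mu)$ is a pointed ball. From now on $W_\mu,A_\mu,W'_\mu$ denote its data, and $J_\mu$ is the kernel of $R_{\leq\mu}\to R_{<\mu}$.

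\begin{proposition}\label{p:graded}
For every $\mu\in X$ the following hold.
\begin{enumerate}
\item[1)] $A_\mu$ is a polynomial ring in finitely many variables, $W_\mu$ and $W'_\mu$ are free of finite rank over it, and $W_\mu\otimes_{A_\mu}W'_\mu\simeq J_\mu$.
\item[2)] $R^{\leq\mu}$ has homology only in degree $0$.
\item[3)] $\Ext^n(W_\mu,k_\nu)$ is finite dimensional for all $n$ and $\nu$. It is zero if $\nu<\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
1) Proposition \ref{p:bound} and its right-hand version give numerators $\rho_\mu,\rho'_\mu$ and the same denominator $\delta_\mu=1/c_{\mu\mu}$. We record left and right weights separately.

Once a degree and a pair of weights are fixed, $R^\Lambda$ and $R_\Lambda$ agree with $R$ in that component for $\Lambda$ large, because an element of $e_\lambda Re_\nu$ has degree at least a constant times $\|\lambda-\nu\|$. So (\ref{eq:schur}) gives
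$$\sum_\mu\frac{\rho_\mu\otimes\rho'_\mu}{\delta_\mu}=\ch R=\sum_\mu\ch J_\mu.$$
On the other hand $J_\mu=W_\mu W'_\mu$. It is spanned by the products $w\,a\,w'$, where $w$ and $w'$ run over the generating families and $a$ runs over the monomials in the generators of $A_\mu$. This spanning family has generating function $\rho_\mu\otimes\rho'_\mu/\delta_\mu$. The equality above forces it to be a basis, for every $\mu$. This proves 1).

2) By 1), $J_\lambda$ is an idempotent ideal of $R_{\leq\lambda}$ which is projective as a left module. So $\Tor_n^{R_{\leq\lambda}}(R_{<\lambda},Y)=0$ for $n>0$ and every $R_{<\lambda}$-module $Y$. By change of rings, $\Tor_n^{R_{\leq\lambda}}(R_{\leq\mu},R_{\leq\mu})=0$ for $n>0$ and $\lambda\geq\mu$. In a fixed internal degree the bar complexes over $R$ and over $R_{\leq\lambda}$ agree for $\lambda$ large. Hence $R_{\leq\mu}\otimes_R^{\mathbf L}R_{\leq\mu}=R_{\leq\mu}$. It follows that $R_{\leq\mu}e_\nu$ satisfies (\ref{eq:univ}) for every $\nu\leq\mu$, which proves 2).

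3) The vanishing follows from 2) and (\ref{eq:univ}). Put $\overline W'_\lambda=k\otimes_{A_\lambda}W'_\lambda$. This is a finite dimensional right module in which the weight $\lambda$ occurs once and all other weights are smaller.

If $\lambda\leq\mu$, then $\overline W'_\lambda\otimes^{\mathbf L}_RW_\mu=\overline W'_\lambda e_\mu$ by 2). If $\lambda>\mu$, then $W'_\lambda\otimes^{\mathbf L}_RW_\mu=e_\lambda W_\mu=0$, and the Koszul resolution over $A_\lambda$ gives $\overline W'_\lambda\otimes^{\mathbf L}_RW_\mu=0$. By induction on $\lambda$, all the spaces $\Tor^R_n(k_\lambda,W_\mu)$ are finite dimensional. They are dual to the spaces $\Ext^n(W_\mu,k_\lambda)$.
\end{proof}

We now return to $H$. Let $\OO_{\leq\mu}\subset\OO(H)$ be the space of matrix coefficients of the rational modules all of whose weights are $\leq\mu$. These subcoalgebras exhaust $\OO(H)$. The dual $\mathbf R_{\leq\mu}$ of $\OO_{\leq\mu}$ is a pseudocompact algebra. We put
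$$\mathbf W_\mu=\mathbf R_{\leq\mu}e_\mu,\qquad \mathbf A_\mu=e_\mu\mathbf R_{\leq\mu}e_\mu,\qquad \mathbf W'_\mu=e_\mu\mathbf R_{\leq\mu},\qquad Q_\mu=\OO_{\leq\mu}/\OO_{<\mu}.$$
Right modules are regarded as left $H$-modules by means of inversion.

\begin{theorem}\label{th:PW}
For every $\mu\in X$ the following hold.
\begin{enumerate}
\item[1)] $\mathbf A_\mu$ is a quotient of $\OO(T^+)^\vee$, and it is a power series ring in finitely many variables. The modules $\mathbf W_\mu$ and $\mathbf W'_\mu$ are free of finite rank over it.
\item[2)] $Q_\mu^\vee\simeq\mathbf W_\mu\otimes_{\mathbf A_\mu}\mathbf W'_\mu$ as $H\times H$-modules.
\item[3)] $H^n(H,\mathbf W_\mu^\vee\otimes k_\nu)$ is finite dimensional for all $n$ and $\nu$.
\item[4)] $H^n(H,(\mathbf W'_\mu)^\vee\otimes k_{-\nu})=0$ for all $n$ if $\nu<\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\OO=\OO(H)$, and let $e$ denote the projection on the weights $>\mu$. Then $\OO_{\leq\mu}$ is the kernel of the first map in the cobar complex
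$$\OO\to\OO e\otimes e\OO\to\OO e\otimes e\OO e\otimes e\OO\to\cdots,$$
where adjacent weights are matched. By Lemma \ref{l:gauss} this complex is filtered by degree, and the filtration is exhaustive and bounded below. The associated graded complex computes the dual of $R^{\leq\mu}$. It is exact in positive degrees by Proposition \ref{p:graded}, 2).

Hence $\gr\OO_{\leq\mu}=R_{\leq\mu}^\vee$. Equivalently, $\mathbf R_{\leq\mu}$ is a complete filtered algebra with associated graded algebra $R_{\leq\mu}$. The argument of (\ref{n:comm}) shows that $\mathbf A_\mu$ is a quotient of $\OO(T^+)^\vee$, and so it is commutative. Now 1) and 2) follow from Proposition \ref{p:graded}, 1) by lifting generators.

The Hochschild complexes in 3) and 4) are filtered in the same way. Their associated graded complexes compute $\Ext^n(W_\mu,k_\nu)$ and its right-hand analogue. So 3) and 4) follow from Proposition \ref{p:graded}, 3).
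\end{proof}

\subsection{Twisting by Frobenius}

If $M$ is an $H\times H$-module, we write $M^{\rm tw}$ for its restriction along $h\mapsto(h,F(h))$. Fix $\chi\in X$. We omit the index $\mu$ when possible, and put
$$E_n=H^n\big(H,(\mathbf W^\vee\otimes\mathbf W'^\vee)^{\rm tw}\otimes k_\chi\big)^\vee.$$
This is a pseudocompact module over $\mathbf A\hot\mathbf A$.

\numero\label{n:koszul} By Theorem \ref{th:PW}, $Q_\mu^\vee$ is resolved by the Koszul complex of $\mathbf W\hot_k\mathbf W'$ on the equations of the diagonal $\Delta\subset\Spec(\mathbf A\hot\mathbf A)$. So the dual of $H^n(H,Q_\mu^{\rm tw}\otimes k_\chi)$ has a finite filtration by subquotients of the Koszul homology groups of $E_0,\dots,E_n$ for these equations.

\begin{proposition}\label{p:large}
For fixed $n$ and $\chi$, we have $H^n(H,Q_\mu^{\rm tw}\otimes k_\chi)=0$ for all but finitely many $\mu$.
\end{proposition}

\begin{proof}
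Let $H_F$ be the scheme-theoretic kernel of $F$. It is an inverse limit of Frobenius kernels of smooth algebraic quotients of $H$. For such a kernel, the spectral sequence of \cite[I.9.14]{Ja} expresses the cohomology in degree $j$ of a module $M$ by means of tensor products of $M$ with at most $j$ Frobenius twists of the dual Lie algebra. The twists multiply weights by at most $q$. So each weight of $H^j(H_F,M)$ differs from a weight of $M$ by a vector of norm at most $qjr$, where $r$ is the largest norm of a root.

The group $H_F$ acts trivially on the twisted factor $\mathbf W'^\vee$. Identifying $H/H_F$ with $H$ by means of $F$, we get a spectral sequence
$$H^i(H,\mathbf W'^\vee\otimes Y_j)\Longrightarrow E_{i+j}^\vee,\qquad Y_j=H^j(H_F,\mathbf W^\vee\otimes k_\chi).$$
For $j\leq n$, every weight $-\nu$ of the $H$-module $Y_j$ satisfies
$$q\|\nu\|\leq\|\mu\|+2\|z_0\|+\|\chi\|+qnr.$$
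As $q\geq2$, this implies $\nu<\mu$ when $\|\mu\|$ is large. The module $Y_j$ is a union of finite dimensional modules, each filtered by such $k_{-\nu}$. By Theorem \ref{th:PW}, 4) we get $E_0=\dots=E_n=0$, and (\ref{n:koszul}) concludes the proof.
\end{proof}

It remains to treat a single $\mu$. We use the positive system of (\ref{n:comm}). Let $V=k[[\pi]]$ and let $y:\mathbf A\to V$ be a local $k$-homomorphism. It defines a continuous character $y:T^+(k)\to1+\pi V$. The elements $a^\vee(1-b\varpi_a)$, with $a$ simple and $b\in k$, generate a dense subgroup of $T^+(k)$. So $y$ is determined by the functions
$$P_a(b)=y\big(a^\vee(1-b\varpi_a)\big).$$
These are restricted power series in $b$ over $V$, that is, polynomials modulo each power of $\pi$. Their coefficients are the images under $y$ of topological generators of $\mathbf A$.

\begin{lemma}\label{l:divisor}
Each $P_a$ is a polynomial. Hence, after a finite extension of $V$, there are finitely many non-zero elements $x_{a,j}\in\pi V$ such that
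$$y(a^\vee(f))=\prod_jf(x_{a,j})\qquad\text{for all }f\in1+\varpi_ak[[\varpi_a]].$$
\end{lemma}

\begin{proof}
In $\mathbf W\otimes_{\mathbf A,y}V$ the vector $e_\mu$ is fixed by $N^+$, and $T^+$ acts on it through $y$. So for $g\in H^+(k)$, the component of weight $\mu$ of $ge_\mu$ is the value of $y$ on the torus component of $g$.

Let $m$ be a large power of $p$. We claim that there are $g_+\in N^+(k)$ and a homomorphism $g_-:\Ga\to N^-$, normalized by $S$ with weight $-a$ or $-2a$, such that $g_+g_-(b)$ has torus component $a^\vee(1-b\varpi_a^m)$. If $2a\notin\Phi$, this is clear from (\ref{n:rankone}). If $2a\in\Phi$, take $g_-(b)=x_{-a}(0,b\eta')$, where $\eta'\neq0$ has trace zero and large valuation. Then take $g_+=x_a(u,v)$ with $v=-\varpi_a^m/\eta'$. A suitable $u$ exists because the norm $L_a\to\bK$ is surjective.

The module $\mathbf W$ has finitely many weights, so $g_-(b)$ acts on it by a polynomial in $b$. Therefore $P_a(b)^m=y(a^\vee(1-b^m\varpi_a^m))$ is a polynomial, and so is $P_a$. Finally $P_a(0)=1$ and $P_a\equiv1\bmod\pi$, so we can write $P_a=\prod_j(1-bx_{a,j})$.
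\end{proof}

\begin{proposition}\label{p:single}
For all $n$, $\chi$ and $\mu$, the space $H^n(H,Q_\mu^{\rm tw}\otimes k_\chi)$ is finite dimensional.
\end{proposition}

\begin{proof}
We first show that each $E_n$ is finitely generated over the second factor $1\otimes\mathbf A$. The Koszul complex of $\mathbf W\hot\mathbf W'$ on the variables of that factor resolves $\mathbf W\otimes(k\otimes_{\mathbf A}\mathbf W')$. Since $k\otimes_{\mathbf A}\mathbf W'$ is finite dimensional, Theorem \ref{th:PW}, 3) shows that the spectral sequence formed by the Koszul homology of the $E_j$ has a finite dimensional abutment in each degree. If $E_0,\dots,E_{n-1}$ are finitely generated, it follows that $E_n\otimes_{1\otimes\mathbf A}k$ is finite dimensional. The topological Nakayama lemma completes the induction.

So the support $Z$ of $E_n$ is closed in $\Spec(\mathbf A\hot\mathbf A)$ and finite over the second factor. By (\ref{n:koszul}) it is enough to prove that $Z\cap\Delta$ is contained in the closed point. Suppose that it is not. Normalizing a curve in $Z\cap\Delta$, we find a point $(y,y)\in Z(V)$ with $y$ a non-trivial character.

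Let $x_{a,j}$ be as in Lemma \ref{l:divisor}. Write $t$ as a series in $\varpi_a$ and put $\tau_{a,j}=t(x_{a,j})$. The set $\mathcal T$ of these values is finite, non-empty, and contained in $\pi V\setminus\{0\}$. Let $\tau_0\in\mathcal T$ have maximal valuation. Then
\begin{equation}\label{eq:tau}
\tau_0^q\notin\mathcal T.
\end{equation}

We now use the substitutions of (\ref{n:subst}). The automorphisms $g_h$ and $g'_h$ are the identity on $S$, so they act on $\mathbf R_{\leq\mu}$, $\mathbf W$, $\mathbf W'$ and $\mathbf A$. Since $F\circ g_h=g'_h\circ F$, the pair $(g_h,g'_h)$ induces a semilinear automorphism of $E_n$. Hence
\begin{equation}\label{eq:orbit}
(y\circ g_h,\ y\circ g_{h^{(q)}})\in Z(V)\qquad\text{for all }h\in k[t].
\end{equation}
The character $y\circ g_h$ is given by the points $g_h(\varpi_a)(x_{a,j})$, at which $t$ takes the values $\tau_{a,j}+\tau_{a,j}^Nh(\tau_{a,j})$.

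These formulas make sense for $h\in V[t]$, and (\ref{eq:orbit}) remains true for such $h$. Indeed, fix a bound on the degree of $h$. An equation of $Z$ in $\OO(T^+)^\vee\hot\OO(T^+)^\vee$, evaluated on the pair (\ref{eq:orbit}), is a restricted power series over $V$ in the coefficients of $h$. It vanishes when these coefficients lie in the infinite field $k$. Reducing modulo the powers of $\pi$, we see that it is zero.

Enlarge $V$ so that it contains the $q$-th roots of the elements of $\mathcal T$, and take
$$h=c\prod_{\tau\in\mathcal T}(t-\tau^{1/q}),\qquad c\in k.$$
Then $h^{(q)}=c^q\prod_\tau(t-\tau)$ vanishes on $\mathcal T$. So the points giving $y\circ g_{h^{(q)}}$ still lie over $\mathcal T$, and this character takes only finitely many values as $c$ varies. On the other hand, by (\ref{eq:tau}), the element $\tau_0+\tau_0^Nh(\tau_0)$ takes infinitely many values, and hence so does $y\circ g_h$. This contradicts the finiteness of $Z$ over the second factor.
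\end{proof}

\subsection{Compact linear groups}

\begin{theorem}\label{th:main}
Let $G$ be a simply connected semisimple group over a local field $K$ of characteristic $p>0$. Every compact open subgroup of $G(K)$ is of type $\FP_\infty$.
\end{theorem}

\begin{proof}
The group $G$ is a product of Weil restrictions of absolutely almost simple, simply connected groups. By (\ref{n:FP}) we may assume that $G$ is absolutely almost simple, and consider only the open pro-$p$ subgroup $U=(H^+)^F$.

By the Lang--Steinberg theorem, $h\mapsto hF(h)^{-1}$ identifies $H/H^F$ with $H$. So $\OO(H)^{\rm tw}$ is induced from the trivial module of $H^F$. Apply Shapiro's lemma to the algebraic quotients of $H$ by congruence subgroups, and pass to the limit. We obtain
$$H^n(H^F,k_\chi)=H^n(H,\OO(H)^{\rm tw}\otimes k_\chi).$$
Rational cohomology commutes with direct limits. Therefore
$$\dim H^n(H^F,k_\chi)\leq\sum_{\mu\in X}\dim H^n(H,Q_\mu^{\rm tw}\otimes k_\chi),$$
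and this is finite by Propositions \ref{p:large} and \ref{p:single}.

Finally $H^F/U=S^F$ is finite abelian of order prime to $p$, and each of its characters is the restriction of some $\chi\in X$. So $H^n(U,k)=H^n(H^F,k[S^F])$ is finite dimensional.
\end{proof}

\numero\label{n:pink} We need the following result of Pink \cite[Theorem 0.2]{Pi}. Let $G_1,\dots,G_m$ be absolutely simple adjoint groups over $K$, and let $\widetilde G$ be the simply connected cover of their product. Let $\Gamma\subset\prod G_j(K)$ be a compact subgroup with Zariski dense image in each factor. Let $\Gamma'\subset\widetilde G(K)$ be the closed subgroup generated by the canonical lifts of the commutators of $\Gamma$. Then $\Gamma'$ is the image, under an isogeny, of an open subgroup of a finite product $\prod\widetilde H_l(K_l)$. Here the $K_l$ are local fields of characteristic $p$, and $\widetilde H_l$ is an absolutely almost simple, simply connected $K_l$-group. The map is proper with finite kernel, so this open subgroup is compact.

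\begin{theorem}\label{th:linear}
Let $K$ be a local field of characteristic $p>0$ and $\Gamma\subset\GL_n(K)$ a topologically finitely generated compact subgroup. If every normal subgroup of $\Gamma$ consisting of unipotent matrices is finite, then $\Gamma$ is of type $\FP_\infty$.
\end{theorem}

\begin{proof}
Let $Y$ be the identity component of the Zariski closure of $\Gamma$. After a finite extension of $K$, the unipotent radical of $Y$ is defined over $K$ and the reductive quotient $M$ is split. The intersection of $\Gamma$ with the unipotent radical is finite by hypothesis. By (\ref{n:FP}) we may replace $\Gamma$ by the image of $\Gamma\cap Y(K)$ in $M(K)$, which is Zariski dense.

Apply (\ref{n:pink}) to the image of $\Gamma$ in the adjoint group of $M$. The closure $C$ of the commutator subgroup of $\Gamma$ is the image of $\Gamma'$ in $M(K)$. So $C$ is the quotient of a compact open subgroup of $\prod\widetilde H_l(K_l)$ by a finite group. By Theorem \ref{th:main} it is of type $\FP_\infty$.

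The group $\Gamma/C$ is finitely generated and abelian, and it has an open pro-$p$ subgroup. It therefore has an open subgroup isomorphic to some $\ZZ_p^d$, and is of type $\FP_\infty$. We conclude by (\ref{n:FP}).
\end{proof}

\begin{corollary}\label{cor:linear}
Let $\Gamma$ be a topologically finitely generated compact linear group over a non-archimedean local field of residue characteristic $p$. Then $\Gamma$ is of type $\FP_\infty$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\Gamma$ has a torsion-free open subgroup.
\item[(b)] The Zariski closure of $\Gamma$ is reductive.
\item[(c)] $\Gamma$ is a just infinite pro-$p$ group.
\end{enumerate}
\end{corollary}

\begin{proof}
In characteristic zero this is Lazard's theorem. In characteristic $p$ we check the hypothesis of Theorem \ref{th:linear}. A group of unipotent matrices is nilpotent and of finite exponent, which settles (a). In case (b), the Zariski closure of a normal unipotent subgroup has trivial identity component. In case (c), the closure of an infinite normal unipotent subgroup would be open. It would then be finitely generated, nilpotent and of finite exponent, and hence finite.
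\end{proof}

\section{Examples and questions}

\subsection{Division algebras}

Let $D$ be a central division algebra over $K$. The group $D^\times$ has no element of order $p$, because $x^p-1=(x-1)^p$. By Corollary \ref{cor:linear}, every finitely generated compact subgroup of $D^\times$ is of type $\FP_\infty$. In particular the pro-$p$ group of principal units of $D$ is coherent: all its finitely generated closed subgroups are finitely presented. This holds for every $p$ and every degree of $D$.

\subsection{Ramified $\SU_3$ in characteristic $2$}

Let $G=\SU_3$ be attached to a ramified quadratic extension in characteristic $2$. In (\ref{n:coord}) we can take $\eta=1$, and we have $\omega(\lambda)<0$. The group law of $U_a$ gives $x_a(u,v)^2=x_a(0,u\bar u)$. So every element with $u\neq0$ has order $4$, and the coordinate line of an affine root of gradient $a$ is not a subgroup of $H$.

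On the line $u=c\varpi_a^j$ the obstruction is the term $c_1c_2\varpi_a^j\bar\varpi_a^j$ in the coordinate $w$. The degree of $c_1c_2$ is smaller, by at least $-\omega(\lambda)$, than that of the coefficients of $w$ in which it appears. So this term disappears in $H_0$, and the line becomes a root subgroup. This illustrates why we construct the filtration on $H_0$ first.

\subsection{The hypotheses of Theorem \ref{th:linear}}

Let $\Gamma\subset\GL_2(\FF_p[[t]])$ be the closed subgroup generated by
$$\begin{pmatrix}1+t&0\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$
It is the pro-$p$ lamplighter group $\FF_p[[t]]\rtimes\ZZ_p$, which is well known not to be finitely presented. So the hypothesis on unipotent subgroups cannot be dropped.

The determinant maps $\PGL_p(\FF_p[[t]])$ onto an infinite elementary abelian $p$-group. So finite generation is not automatic in Theorem \ref{th:linear}, and simple connectedness cannot be dropped from Theorem \ref{th:main}.

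\subsection{Some questions}

\begin{question}
Does the converse of Theorem \ref{th:linear} hold? That is, can a compact subgroup of $\GL_n(K)$ of type $\FP_\infty$ have an infinite normal subgroup of unipotent matrices?
\end{question}

\begin{question}
Let $U$ be the pro-$p$ radical of an Iwahori subgroup of $G(K)$. How fast does $\dim H^n(U,\FF_p)$ grow with $n$? Does it depend on the splitting field of $G$, or only on $q$ and on the local Dynkin diagram with its Frobenius action?
\end{question}

\end{document}
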